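\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Slow}{\mathrm{Slow}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{On Flats with Slow Cusp Excursions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the quotient of a semisimple Lie group by an irreducible non-uniform lattice, and suppose that the part of $X$ at depth $z$ has volume of order $e^{-kz}$. Kleinbock and Margulis proved that almost every $r$-dimensional flat in $X$ makes excursions of depth $(r/k)\log T$ at distance $T$ from its origin. We show that the slowest rate attained on a set of full Hausdorff dimension is exactly $((r-1)/k)\log T+O(1)$, and that any slower rate lowers the dimension by a definite amount. This is the exponent which Badziahin and Velani predicted in Littlewood's problem, with no loss of an iterated logarithm. We give applications to multiplicative approximation over number fields and to products of linear forms. Both halves of the theorem come from one maximal inequality.
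\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Main Result}

Write $\langle x\rangle$ for the distance from a real number $x$ to the nearest integer. Littlewood's conjecture predicts that for $d\ge2$ no vector in $\R^d$ satisfies
\begin{equation}\label{eq:mad}
\liminf_{q\to\infty}q\,h(q)\langle q\alpha_1\rangle\dotsm\langle q\alpha_d\rangle>0
\end{equation}
with $h=1$. For $h(q)=(\log q)^\lambda$, almost every vector satisfies \eqref{eq:mad} if $\lambda>d$, and almost none does otherwise \cite{Gal}. Sets of solutions of full Hausdorff dimension exist for smaller $h$. For $d=2$ they were found by Bugeaud and Moshchevitin \cite{BM} with $h=(\log q)^2$, and by Badziahin \cite{Bad} with $h=\log q\log\log q$. Fregoli and Kleinbock \cite{FK} reached $(\log q)^{d-1}\log\log q$ for every $d$. For $d=2$, Badziahin and Velani \cite{BV} conjectured that the true threshold is $\log q$, exactly one logarithm below the threshold for measure.

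By the multiplicative Dani correspondence of \cite{FK}, inequality \eqref{eq:mad} says that an orbit of a cone of diagonal matrices goes to infinity slowly. How slowly such orbits can go is a question about any non-compact homogeneous space. We answer it in that generality, at the level of Hausdorff dimension.

Throughout, $G$ is a connected semisimple Lie group with trivial centre and no compact factors, and $\Gamma<G$ is an irreducible non-uniform lattice. We put $X=G/\Gamma$ and denote its invariant probability measure by $\mu$. Let $\mf a$ be a Cartan subspace of the Lie algebra $\mf g$. For $t\in\mf a$ put $a_t=\exp t$ and $|t|=\max_\alpha|\alpha(t)|$, where $\alpha$ runs over the restricted roots.

Depth in the cusps is measured by a \emph{$k$-distance-like} function $\Delta:X\to\R$. This is a uniformly continuous function such that
\begin{equation}\label{eq:DL}
\mu\{\Delta\ge z\}\asymp e^{-kz}\qquad(z\ge0).
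\end{equation}
The distance to a fixed point of the associated locally symmetric space is such a function, for some $k>0$ \cite[\S5]{KM99}.

Let $\mc C$ be a closed cone with non-empty interior in an $r$-dimensional subspace of $\mf a$, where $r\ge1$. The logarithm law for flats \cite[Theorems 1.9 and 1.10]{KM99} states that
\begin{equation}\label{eq:loglaw}
\limsup_{t\in\mc C,\ |t|\to\infty}\frac{\Delta(a_tx)}{\log|t|}=\frac rk\qquad\text{for almost every }x\in X.
\end{equation}
Our main result describes the threshold for dimension, up to an additive constant in the depth.

\begin{theorem}\label{thm:main}
There is $\beta_1=\beta_1(G,\Gamma)>0$ with the following property. Let $\varphi:[0,\infty)\to[0,\infty)$ be non-decreasing, and consider the set
\begin{equation}\label{eq:set}
\Big\{x\in X:\ \sup_{t\in\mc C}\big(\Delta(a_tx)-\varphi(|t|)\big)<\infty\Big\}.
\end{equation}
If $T^{r-1}e^{-k\varphi(T)}$ is bounded, then this set has full Hausdorff dimension in every non-empty open subset of $X$. Otherwise its dimension is at most $\dim G-\beta_1$.
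\end{theorem}

In particular, for $r\ge2$ the points at which the upper limit in \eqref{eq:loglaw} is at most $\gamma$ form a set of full dimension if and only if $\gamma\ge(r-1)/k$.

For $r=1$ the theorem recovers the abundance of bounded orbits of a diagonal flow \cite{KM96}; see \cite{KN} for recent work on bounded trajectories along quasi-rays. In higher rank bounded orbits can be very scarce \cite{EKL}, and Theorem \ref{thm:main} says exactly how much growth must be allowed to restore abundance.

The theorem does not decide Littlewood's conjecture. It concerns the whole space $X$, rather than the $d$-dimensional family of lattices which encodes \eqref{eq:mad}. Nor does it give the exact dimension below the threshold.

\subsection{Arbitrary Sets of Times}

The proof uses neither the cone nor the monotonicity of $\varphi$. Let $\mc T\subset\mf a$ be any $1$-separated set and let $\phi:\mc T\to[0,\infty)$ be any function. Put
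\[
\Slow(\phi)=\Big\{x\in X:\ \sup_{t\in\mc T}\big(\Delta(a_tx)-\phi(t)\big)<\infty\Big\},
\qquad
S(m)=\sum_{\substack{t\in\mc T\\ m\le|t|<m+1}}e^{-k\phi(t)}.
\]
The measure of $\Slow(\phi)$ is governed by the convergence of $\sum S(m)$. Its dimension turns out to be governed by the boundedness of $S(m)$.

\begin{theorem}\label{thm:general}
There is $\beta_2=\beta_2(G,\Gamma)>0$ such that the following holds.
\begin{itemize}
\item[(i)] If $S$ is bounded, then $\Slow(\phi)$ has full Hausdorff dimension in every non-empty open subset of $X$. Only the upper bound in \eqref{eq:DL} is needed here.
\item[(ii)] Suppose that for every $M$ the set $\{m\in\N:S(m)\ge M\}$ has upper density at least $\varrho$. Then $\dim\Slow(\phi)\le\dim G-\beta_2\varrho$.
\end{itemize}
\end{theorem}

\subsection{Further Applications}

Let $K$ be a number field with $s$ archimedean places, and let $K_\infty=\prod_vK_v$. Products over $v$ always run over these places. We write $n_v=[K_v:\R]$ and $|\cdot|_v=|\cdot|^{n_v}$, and we let $H$ be the Weil height relative to $K$.

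\begin{cor}\label{cor:nf}
Let $\lambda\ge0$. The set of $\alpha\in K_\infty$ such that
\begin{equation}\label{eq:roth}
\inf_{\xi\in K}H(\xi)^2\big(\log 2H(\xi)\big)^\lambda\prod_v\min\{1,|\alpha_v-\xi|_v\}>0
\end{equation}
has full Hausdorff dimension if and only if $\lambda\ge s-1$.
\end{cor}

For almost every lattice in $\R^n$, the critical logarithmic exponent for the product of the coordinates is $n-1$. In composite dimensions, applying Theorem \ref{thm:general} to intermediate groups gives large families with much smaller exponents.

\begin{cor}\label{cor:forms}
Let $l\ge2$ divide $n$. The unimodular lattices $\Lambda\subset\R^n$ such that
\[
\inf_{x\in\Lambda\setminus\{0\}}|x_1\dotsm x_n|\,\big(\log(2+\|x\|)\big)^{n-n/l-1}>0
\]
form a set of Hausdorff dimension at least $nl-1$.
\end{cor}

For example, when $n=4$ a single logarithm suffices on a set of dimension at least $7$. With no logarithm the dimension is $3$ \cite{EKL}.

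As a complement, Appendix \ref{app} shows that the analogue of Littlewood's conjecture over $K$ holds without exceptions when $s\ge3$. This is a short deduction from Berend's theorem and is independent of the rest of the paper.

\section{Techniques and Overview of the Proof}

We subdivide a small cube in $G$ into cubes of side about $R^{-n}$, where $R$ is a large integer. The conditions attached to the times $t$ with $|t|\approx n\log R$ are essentially constant on each such cube. We call these times the $n$-th \emph{row}. At the critical rate a row contains about $n^{r-1}$ conditions, and together they exclude a small but fixed proportion of $X$.

The difficulty is that mixing makes a target of measure $n^{1-r}$ equidistribute only after about $\log n$ subdivisions. In the method of Peres and Schlag \cite{PS}, a delay of this length costs a factor $\log n$. That is the size of the factor $\log\log q$ in \cite{Bad,FK}.

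We avoid the delay by treating a row as a single target. Inside a Weyl chamber, a row is a level set of the highest root. The whole excluded set therefore grows only by a bounded factor when it is thickened by a suitable conjugate of the unit ball in the copy of $\SL_2(\R)$ attached to that root. The conjugates belonging to consecutive rows are far apart, so the spectral gap of this one copy of $\SL_2(\R)$ applies at every step, however many times the row contains. The outcome is the maximal inequality of Proposition \ref{prop:max}.

In Section \ref{sec:lower} we call a point dangerous if it violates a condition of the current row, or if many nearby points are dangerous at the next level. The maximal inequality shows that the dangerous sets stay small, although they look infinitely far ahead. In Section \ref{sec:upper} the same inequality shows that a row with many targets is very hard to avoid.

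The model for both arguments is the pair of estimates for a walk on an expander graph to remain in a given set \cite{AKS,AFWZ}. Deleting points with many deleted neighbours is also familiar from invariant percolation on trees \cite{Hag}. For one-parameter flows, mixing was used to bound dimension from below in \cite{KM96} and from above in \cite{KMi}.

Implied constants may depend on $G$, $\Gamma$ and $\Delta$. They do not depend on $n$, or on $R$ unless this is indicated.

\section{Spectral Gap}

For a probability measure $\nu$ on $G$ put $P_\nu f(x)=\int f(gx)\,d\nu(g)$, so that $P_\nu P_{\nu'}=P_{\nu'*\nu}$. We write $P_g$ when $\nu=\delta_g$. We call $\nu$ \emph{smooth} if it has a smooth compactly supported density. Let $L^2_0$ be the space of functions of mean zero in $L^2(X)$.

We use exponential mixing in the following form \cite[Theorem 1.12 and Corollary 3.5]{KM99}. There is $\beta_0>0$ such that for smooth $\nu$ and $f_1,f_2\in L_0^2$,
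\begin{equation}\label{eq:mix}
|\langle P_gP_\nu f_1,P_\nu f_2\rangle|\ll_\nu\|\mathrm{Ad}\,g\|^{-\beta_0}\|f_1\|_2\|f_2\|_2 .
\end{equation}

\begin{lem}\label{lem:gap}
Let $\iota:\SL_2(\R)\to G$ be a non-trivial homomorphism, and put $d_R=\mathrm{diag}(R^{1/2},R^{-1/2})$ for $R\ge1$. There is $\beta>0$ such that for every smooth probability measure $\chi$ on $\SL_2(\R)$,
\[
\|P_{\iota_*\chi}P_{\iota(d_R)}P_{\iota_*\chi}\|_{L^2_0\to L^2_0}\ll_\chi R^{-\beta}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:mix} there is an integer $m$ such that the representation of $\SL_2(\R)$ on $L^2_0$ has a dense set of vectors whose matrix coefficients lie in $L^{2m}$. Cowling, Haagerup and Howe \cite{CHH} show that in such a representation the matrix coefficient of any two unit $\mathrm{SO}(2)$-eigenvectors is bounded by $\Xi^{1/m}$. Here $\Xi$ is the Harish-Chandra function, and $\Xi(d_R)\ll R^{-1/4}$.

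Since $\chi$ is smooth, the components of weight $i$ of $P_{\iota_*\chi}f$ and of $P_{\iota_*\chi}^*f$ have norm $\ll_\chi(1+i^2)^{-1}\|f\|_2$. Summing over pairs of weights proves the lemma.
\end{proof}

\begin{lem}\label{lem:second}
Let $\mc F\subset\mf a$ be finite, non-empty and $1$-separated, and let $z_t\ge0$ for $t\in\mc F$. Then
\[
\mu\{x:\Delta(a_tx)\le z_t\text{ for all }t\in\mc F\}\ll\Big(\sum_{t\in\mc F}e^{-kz_t}\Big)^{-1}.
\]
\end{lem}

\begin{proof}
Fix a smooth $\nu$. Choose $c$ with $|\Delta(gx)-\Delta(x)|<c$ for all $x\in X$ and all $g$ in the support of $\nu$. The function $h_t=P_\nu\one_{\{\Delta\ge z_t+c\}}$ vanishes where $\Delta\le z_t$, and its mean is $p_t\asymp e^{-kz_t}$. By \eqref{eq:mix}, the variance of $\sum_th_t(a_tx)$ is
\[
\ll\sum_{t,t'}e^{-\beta_0|t-t'|}\sqrt{p_tp_{t'}}\ll\sum_tp_t.
\]
Chebyshev's inequality completes the proof.
\end{proof}

\section{Rows and Adapted Neighbourhoods}\label{sec:rows}

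A \emph{type} $j$ consists of a closed Weyl chamber of $\mf a$ and a simple ideal $\mf g'$ of $\mf g$. Let $\theta$ be the highest restricted root of $\mf g'$ for this chamber, and let $\mf a_j$ be the set of $t$ in the chamber with $\theta(t)=|t|$. The number $J$ of types is finite, and the cones $\mf a_j$ cover $\mf a$.

Let $R\ge10$ be an integer and put $L=\log R$. For $n\ge1$ the $n$-th row of type $j$ is
\[
\mc T_n^j=\{t\in\mc T\cap\mf a_j:\ (n-1)L\le|t|<nL\}.
\]

Choose a basis of $\mf g$ in which each vector lies in one simple ideal and in one weight space of $\mf a$. Write $|Y|_\infty$ for the supremum norm in this basis. In this section and the next we fix a type and omit it from the notation.

Let $\mf p$ be the sum of the weight spaces of $\mf g'$ with zero or negative weight. Let $\mf u$ be the sum of the positive root spaces of $\mf g'$ and of all the other simple ideals. Thus $\mf g=\mf p\oplus\mf u$. For $n\ge0$ assign to the $i$-th basis vector the size
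\[
w_i=\begin{cases}R^{-n}&\text{if it lies in }\mf u,\\ R^{n}&\text{if it lies in }\mf g_{-\theta},\\ 1&\text{otherwise,}\end{cases}
\]
and put $\|Y\|_n=\max_i|Y_i|/w_i$. Then $\|\cdot\|_0=|\cdot|_\infty$, and
\begin{equation}\label{eq:mono}
\|Y\|_{n+1}\le\|Y\|_n\qquad(Y\in\mf p).
\end{equation}

\begin{lem}\label{lem:bracket}
We have $\|[Y,Z]\|_n\ll\|Y\|_n\|Z\|_n$.
\end{lem}

\begin{proof}
It suffices to show that $w_iw_{i'}\le w_{i''}$ whenever the $i''$-th basis vector occurs in the bracket of the $i$-th and the $i'$-th. This is clear in the ideals other than $\mf g'$.

In $\mf g'$, let the two vectors have weights $\alpha$ and $\alpha'$. Suppose first that neither weight is $-\theta$. Then $w_iw_{i'}\le1$. If moreover $\alpha+\alpha'$ is positive, then so is one of $\alpha,\alpha'$, and $w_iw_{i'}\le R^{-n}$.

Suppose now that $\alpha=-\theta$. As $\theta$ is the highest root, $\alpha'$ is zero or positive. If it is zero, both sides equal $R^n$. If it is positive, then $w_iw_{i'}=1$ and $\alpha'-\theta$ is not positive, so $w_{i''}\ge1$.
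\end{proof}

By Lemma \ref{lem:bracket} there is $\sigma>0$, independent of $n$, $R$ and the type, such that the following holds on the ball $\|\cdot\|_n<100\sigma$.
\begin{itemize}
\item The Baker--Campbell--Hausdorff series $Y\star Z$ converges, and both of its partial derivatives are within $1/4$ of the identity in the operator norm of $\|\cdot\|_n$.
\item The exponential map is injective. (Recall that $G$ is an adjoint group.)
\item The density of Haar measure in exponential coordinates lies between two positive constants.
\end{itemize}
Put $W_n(\tau)=\exp\{\|Y\|_n<\tau\}$ and $W_n=W_n(\sigma)$. These sets are open and symmetric. For $\tau,\tau'\le10\sigma$ we have
\begin{equation}\label{eq:prod}
W_n(\tau)W_n(\tau')\subset W_n\big(\tfrac54(\tau+\tau')\big),
\end{equation}
and the ratio of the Haar measures of $W_n(\tau)$ and $W_n(\tau')$ is $\asymp(\tau/\tau')^{\dim G}$. Choose a maximal family of points $g_i\in W_n(3\sigma)$ such that the sets $W_n(\sigma/3)g_i$ are disjoint. Comparing measures, we see that
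\begin{equation}\label{eq:cover}
W_n(3\sigma)\text{ is covered by }O(1)\text{ translates }W_ng_i .
\end{equation}

The neighbourhood $W_n$ is harmless for all the times of the $n$-th row at once.

\begin{lem}\label{lem:harmless}
There is $c_R>0$, independent of $n$, such that $|\Delta(a_twx)-\Delta(a_tx)|\le c_R$ for all $t\in\mc T_n$, $w\in W_n$ and $x\in X$.
\end{lem}

\begin{proof}
The map $\mathrm{Ad}\,a_t$ multiplies the basis vectors in $\mf u$ by at most $R^n$, those in $\mf p$ by at most $1$, and those in $\mf g_{-\theta}$ by at most $R^{1-n}$. Hence $a_twa_t^{-1}\in\exp\{|Y|_\infty\le\sigma R\}$. The claim follows from the uniform continuity of $\Delta$.
\end{proof}

\section{The Maximal Inequality}

Let $b_n$ be the image under $\exp$ of normalised Lebesgue measure on the cube $|Y|_\infty<\sigma R^{-n}$. This measure does not depend on the type, and it is carried by $W_n$. For a bounded Borel function $f\ge0$ on $X$ put
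\[
A_nf=P_{b_n}f,\qquad M_nf(x)=\sup_{w\in W_n}f(wx).
\]
The function $M_nf$ is lower semicontinuous, and $M_n\one_E=\one_{W_nE}$.

\begin{prop}\label{prop:max}
There are $C\ge1$ and $\beta>0$, depending only on $G$ and $\Gamma$, with the following property. For every $n\ge1$ and every bounded Borel $f\ge0$ there is a function $F\ge0$ such that
\[
M_nA_nf\le C\|M_{n+1}f\|_1+F,\qquad \|F\|_2\le CR^{-\beta}\|M_{n+1}f\|_2 .
\]
\end{prop}

\begin{proof}
Choose an $\mf{sl}_2$-triple $(E_+,E_0,E_-)$ with $E_\pm\in\mf g_{\pm\theta}$ and $E_0\in\mf a\cap\mf g'$. Let $\iota:\SL_2(\R)\to G$ be the corresponding homomorphism. Fix a smooth probability measure $\chi$ on $\SL_2(\R)$, supported so close to the identity that $\iota_*\chi$ is carried by elements $\exp Y$ with $Y$ in the span of the triple and $|Y|_\infty<\sigma$.

Let $\chi_n$ be the image of $\chi$ under $g\mapsto\iota(d_R^{-n}gd_R^{n})$. This conjugation multiplies $E_\pm$ by $R^{\mp n}$, so $\chi_n$ is carried by $W_n$. By Lemma \ref{lem:gap},
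\begin{equation}\label{eq:gap}
\|P_{\chi_n}P_{\chi_{n+1}}\|_{L^2_0\to L^2_0}\ll R^{-\beta}.
\end{equation}

Let $\pi_n$ be the image under $\exp$ of normalised Lebesgue measure on $\{Y\in\mf p:\|Y\|_n<\sigma\}$. By \eqref{eq:mono} it is carried by $W_{n+1}$. Let $\omega_\tau$ be normalised Haar measure on $W_n(\tau)$. We claim that
\begin{equation}\label{eq:dom}
\pi_n*b_n\le O(1)\,\omega_{3\sigma}.
\end{equation}
Indeed, $\pi_n*b_n$ is the law of $\exp(Y\star(Z'+Z''))$, where $Y,Z''\in\mf p$ and $Z'\in\mf u$ are independent, $\|Z''\|_n<\sigma$, and $Y+Z'$ is uniformly distributed in the ball $\|\cdot\|_n<\sigma$. For fixed $Z''$, the derivative of the map $Y+Z'\mapsto Y\star(Z'+Z'')$ is within $1/2$ of the identity. This map is therefore injective, with Jacobian at least $2^{-\dim G}$. Its values lie in the ball of radius $3\sigma$, and \eqref{eq:dom} follows.

Now put
\[
f^*(x)=\sup_{w\in W_{n+1}(3\sigma)}f(wx),\qquad u=P_{\chi_{n+1}}f^* .
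\]
By \eqref{eq:cover} we have $\|f^*\|_i\ll\|M_{n+1}f\|_i$ for $i=1,2$. By \eqref{eq:prod} we have $f(y)\le f^*(hh'y)$ for all $h,h'\in W_{n+1}$. Averaging $h$ over $\chi_{n+1}$ and $h'$ over $\pi_n$ gives $f\le P_{\pi_n}u$. Hence
\[
A_nf\le P_{\pi_n*b_n}u\ll P_{\omega_{3\sigma}}u .
\]
For $w,h\in W_n$ we have $W_n(3\sigma)w\subset W_n(5\sigma)\subset hW_n(8\sigma)$. So $\omega_{3\sigma}*\delta_w\le O(1)\,\delta_h*\omega_{8\sigma}$. Averaging $h$ over $\chi_n$ and taking the supremum over $w$, we obtain
\[
M_nA_nf\ll P_{\omega_{8\sigma}}P_{\chi_n}P_{\chi_{n+1}}f^* .
\]
It remains to split $f^*$ into its mean and a function in $L^2_0$, and to apply \eqref{eq:gap} to the latter. As there are finitely many types, $C$ and $\beta$ can be chosen to serve all of them.
\end{proof}

\section{Dangerous Sets and the Cantor Construction}\label{sec:lower}

The following subdivision is shared by all types. For $x_0\in X$ put $\psi(Y)=\exp(Y)x_0$. The \emph{cube of level $1$} is the closed cube in $\mf g$ with centre $0$ and side $\sigma/(2R)$. Each cube of level $n$ is divided into $R^{\dim G}$ equal closed cubes of level $n+1$, which we call its children. On the cube of level $1$ the map $\psi$ is a local diffeomorphism.

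\begin{lem}\label{lem:cube}
There is $C_1=C_1(G)\ge1$ such that, if $Y$ lies in a cube $Q$ of level $n$ and $f\ge0$ is Borel, then
\[
\psi(Q)\subset W_n\psi(Y)\qquad\text{and}\qquad\frac1{\mathrm{vol}\,Q}\int_Qf\circ\psi\le C_1A_nf(\psi(Y)).
\]
\end{lem}

\begin{proof}
We have $\psi(Y')=\exp(Y'\star(-Y))\psi(Y)$. The map $Y'\mapsto Y'\star(-Y)$ vanishes at $Y$, and its derivative is within $1/4$ of the identity. So it maps $Q$ injectively into the cube $|\cdot|_\infty<\sigma R^{-n}$, with Jacobian $\gg1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(i)]
Let $O\subset X$ be open and non-empty. Let $O'$ be a non-empty open set whose closure is compact and contained in $O$. Put $\delta=1/(2JC_1)$, and fix $\varepsilon>0$ with
\[
4C\varepsilon\le\delta,\qquad 2J\varepsilon<\mu(O').
\]
Take $R$ so large that $8C^2R^{-2\beta}\le\delta^2$, and that $\psi$ maps the cube of level $1$ into $O$ whenever $x_0\in O'$. For $z\ge c_R$ put
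\[
E_n^j=\{x:\Delta(a_tx)>\phi(t)+z\text{ for some }t\in\mc T_n^j\}.
\]
By Lemma \ref{lem:harmless} and the upper bound in \eqref{eq:DL},
\[
\mu(W_n^jE_n^j)\ll(L+2)\,e^{-k(z-c_R)}\sup_mS(m).
\]
We choose $z$ so large that $\mu(W_n^jE_n^j)\le\varepsilon$ for all $n$ and $j$.

For a Borel set $E$ put $\Phi_n(E)=\{A_n\one_E>\delta\}$. Suppose that $\mu(W_{n+1}^jE)\le2\varepsilon$, and apply Proposition \ref{prop:max} to $\one_E$. On $W_n^j\Phi_n(E)$ we have $M_nA_n\one_E>\delta$, and hence $F>\delta/2$. Chebyshev's inequality gives
\begin{equation}\label{eq:contract}
\mu\big(W_n^j\Phi_n(E)\big)\le4\delta^{-2}C^2R^{-2\beta}\mu(W_{n+1}^jE)\le\varepsilon .
\end{equation}

For $N\ge1$ define sets by downward induction on $n$:
\[
D_{n,N}^j=\varnothing\quad(n>N),\qquad D_{n,N}^j=E_n^j\cup\Phi_n(D_{n+1,N}^j)\quad(n\le N).
\]
By \eqref{eq:contract} we have $\mu(W_n^jD_{n,N}^j)\le2\varepsilon$ throughout. These sets increase with $N$, and we call their union $D_n^j$ the \emph{dangerous set}. By monotone convergence,
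\begin{equation}\label{eq:danger}
\mu(D_n^j)\le2\varepsilon,\qquad D_n^j=E_n^j\cup\Phi_n(D_{n+1}^j).
\end{equation}

Choose $x_0\in O'$ outside $\bigcup_jD_1^j$. Call a cube of level $n$ \emph{safe} if it contains a point $Y$ with $\psi(Y)\notin\bigcup_jD_n^j$. The cube of level $1$ is safe.

Let $Q$ be a safe cube of level $n$, and let $Y$ be such a point. By \eqref{eq:danger} we have $A_n\one_{D_{n+1}^j}(\psi(Y))\le\delta$ for each $j$. By Lemma \ref{lem:cube}, the part of $Q$ which $\psi$ maps into $\bigcup_jD_{n+1}^j$ has relative volume at most $JC_1\delta=1/2$. Every unsafe child of $Q$ is contained in this part. So at least half of the children of $Q$ are safe.

Starting from level $1$, retain $\lceil R^{\dim G}/2\rceil$ safe children of each retained cube. By the mass distribution principle, the resulting Cantor set $\mc K$ satisfies
\[
\dim\mc K\ge\dim G-\frac{\log2}{\log R}.
\]
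For $Y\in\mc K$ and all $n,j$, Lemma \ref{lem:cube} shows that $\psi(Y)\in W_n^jx$ for some $x\notin E_n^j$. By Lemma \ref{lem:harmless} it follows that $\Delta(a_t\psi(Y))\le\phi(t)+z+c_R$ for every $t\in\mc T$. Thus $\psi(\mc K)\subset O\cap\Slow(\phi)$. Letting $R\to\infty$ completes the proof.
\end{proof}

\section{The Dimension Drop}\label{sec:upper}

\begin{proof}[Proof of Theorem \ref{thm:general}(ii)]
By the countable stability of dimension, it suffices to fix $z\ge0$ and to bound the dimension of
\[
Z=\{x:\Delta(a_tx)\le\phi(t)+z\text{ for all }t\in\mc T\}.
\]
Let $S_j$ be the part of the sum $S$ coming from $\mf a_j$. Upper density is subadditive and there are finitely many types. So there is a single type $j$ such that $\{m:S_j(m)\ge M\}$ has upper density at least $\varrho/J$ for every $M$. We fix this type and put
\[
Z_n=\{x:\Delta(a_tx)\le\phi(t)+z+c_R\text{ for all }t\in\mc T_n\}.
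\]
By Lemma \ref{lem:harmless} we have $W_nZ\subset Z_n$.

Call $n$ \emph{heavy} if $\mu(W_nZ_n)\le R^{-2\beta}$. By Lemmas \ref{lem:harmless} and \ref{lem:second}, this holds as soon as $\sum_{t\in\mc T_n}e^{-k\phi(t)}$ exceeds a constant depending on $R$ and $z$. An interval $[m,m+1)$ meets at most two of the intervals $[(n-1)L,nL)$, and each of the latter meets at most $L+2\le2L$ of the former. So the number $h(N)$ of heavy $n\le N$ satisfies
\begin{equation}\label{eq:heavy}
\limsup_{N\to\infty}\frac{h(N)}N\ge\frac{\varrho}{2J}.
\end{equation}

Fix $N$, and define $f_{N+1}=1$ and $f_n=\one_{Z_n}A_nf_{n+1}$ for $n\le N$. Then $M_nf_n\le\one_{W_nZ_n}M_nA_nf_{n+1}$, and Proposition \ref{prop:max} gives
\[
\|M_nf_n\|_2\le C\big(\mu(W_nZ_n)^{1/2}+R^{-\beta}\big)\|M_{n+1}f_{n+1}\|_2 .
\]
Consequently
\begin{equation}\label{eq:f1}
\|f_1\|_2\le(2C)^NR^{-\beta h(N)}.
\end{equation}

Fix $x_0$ and the associated map $\psi$. For a cube $Q$ of level $n\le N+1$, let $\eta(Q)$ be the proportion of its subcubes of level $N+1$ which meet $\psi^{-1}(Z)$. We claim that
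\[
\eta(Q)\le C_1^{N+1-n}f_n(\psi(Y))\qquad\text{for all }Y\in Q.
\]
This is trivial if $n=N+1$ or $\eta(Q)=0$. Otherwise $\psi(Q)\subset W_nZ\subset Z_n$. Since $\eta(Q)$ is the average of $\eta$ over the children of $Q$, the claim follows by downward induction from Lemma \ref{lem:cube}.

Integrate the claim over the cube of level $1$ and use \eqref{eq:f1}. The number of cubes of level $N+1$ which meet $\psi^{-1}(Z)$ is then
\[
\ll_{R,x_0}(2CC_1)^NR^{N\dim G-\beta h(N)} .
\]
Countably many such charts cover $X$. In view of \eqref{eq:heavy},
\[
\dim Z\le\dim G-\frac{\beta\varrho}{2J}+\frac{\log(2CC_1)}{\log R}.
\]
Letting $R\to\infty$ proves the assertion with $\beta_2=\beta/(2J)$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and the Corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mc T$ be a maximal $1$-separated subset of $\mc C$. By comparing volumes, $\mc T$ has $O_{\mc C}((1+m)^{r-1})$ points with $m\le|t|<m+1$, and $\gg_{\mc C}m^{r-1}$ points with $m\le|t|<m+3$.

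Suppose that $T^{r-1}e^{-k\varphi(T)}$ is bounded. Put $\phi(t)=\frac{r-1}k\log(2+|t|)$. Then $S$ is bounded, so Theorem \ref{thm:general}(i) applies. Both $\phi(t)$ and $\Delta(a_tx)$ change by $O(1)$ when $t$ moves by at most $1$, and $\phi(t)\le\varphi(|t|)+O(1)$. So $\Slow(\phi)$ is contained in the set \eqref{eq:set}.

In the other case put $\phi(t)=\varphi(|t|)$, so that \eqref{eq:set} is contained in $\Slow(\phi)$. Since $\varphi$ is non-decreasing, for each $M$ there are arbitrarily large $T$ such that $S(m)\ge M$ for at least one of any three consecutive integers $m\in[T/2,T-1]$. Theorem \ref{thm:general}(ii) applies with $\varrho=1/6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nf}]
Let $G=\prod_v\mathrm{PSL}_2(K_v)$, let $\Gamma$ be the image of $\SL_2(\mc O_K)$, and put
\[
\Delta(g\Gamma)=-\log\min_{y\in\mc O_K^2\setminus\{0\}}\prod_v\|g_vy\|_v .
\]
Here $\|\cdot\|_v$ is the maximum of the normalised absolute values of the coordinates. In upper half-space coordinates at a cusp, with heights $h_v$, we have $e^{2\Delta}\asymp\prod h_v^{n_v}$. The part of the cusp where this product exceeds $U$ has volume $\asymp1/U$. So $\Delta$ is $2$-distance-like.

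Take $a_t=(\mathrm{diag}(e^{t_v},e^{-t_v}))_v$, and let $\mc C$ be the cone where all $t_v\ge0$. Then $r=s$. Put $\varphi(T)=\frac\lambda2\log(2+T)$. By Theorem \ref{thm:main}, the set \eqref{eq:set} has full dimension if and only if $\lambda\ge s-1$.

Outside a set of positive codimension, each element of $G$ is uniquely of the form $bu_\alpha$, with $b$ lower triangular and $u_\alpha=\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$. The conjugates $a_tba_t^{-1}$ with $t\in\mc C$ are bounded, so membership of $bu_\alpha\Gamma$ in \eqref{eq:set} depends only on $\alpha$. It remains to show that it is equivalent to \eqref{eq:roth}. Implied constants may now depend on $\alpha$ and $\lambda$.

Membership means that
\begin{equation}\label{eq:dyn}
\prod_v\max\{e^{n_vt_v}|q\alpha_v-p|_v,\ e^{-n_vt_v}|q|_v\}^2\gg(2+|t|)^{-\lambda}
\end{equation}
for all $t\in\mc C$ and all non-zero $(p,q)\in\mc O_K^2$. This is automatic when $q=0$. For $q\ne0$ put
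\[
\xi=p/q,\qquad\rho=\prod_v\min\{1,|\alpha_v-\xi|_v\},\qquad V=\prod_v\max\{|q|_v,|q\alpha_v-p|_v\}^2 .
\]
We have $V\gg H(\xi)^2$. By the finiteness of the class group, each $\xi$ has a representation with $V\asymp H(\xi)^2$. Either of \eqref{eq:roth} and \eqref{eq:dyn} forces $\rho>0$. The minimum over $\mc C$ of the left-hand side of \eqref{eq:dyn} is then $V\rho$, and it is attained at a point with $|t|\ll\log(1/\rho)$.

Thus \eqref{eq:dyn} implies $H(\xi)^2\rho\gg(2+\log(1/\rho))^{-\lambda}$. If $\rho\ge H(\xi)^{-3}$, this gives the bound required in \eqref{eq:roth}. If $\rho<H(\xi)^{-3}$, it gives $\rho\gg1$, which also suffices.

Conversely, assume \eqref{eq:roth}. If the left-hand side of \eqref{eq:dyn} is less than $1$, then $V\le\exp(2\sum n_vt_v)$, and so $\log2H(\xi)\ll2+|t|$. The left-hand side is then at least $V\rho\gg(\log2H(\xi))^{-\lambda}\gg(2+|t|)^{-\lambda}$.
\end{proof}

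\begin{proof}[Proof of Corollary \ref{cor:forms}]
Let $K$ be totally real of degree $m=n/l$, and let $\Lambda_0\subset(\R^l)^m$ be the image of $\mc O_K^l$, scaled to covolume $1$. Let $G=\mathrm{PSL}_l(\R)^m$, let $\Gamma$ be the image of $\SL_l(\mc O_K)$, and put
\[
\Delta(g\Gamma)=-\log\min_{x\in g\Lambda_0\setminus\{0\}}\|x\|_\infty .
\]
Siegel's mean value formula over $K$ \cite{Wei} gives $\mu\{\Delta\ge z\}\ll e^{-nz}$. The rank of $G$ is $r=n-m$. As in the proof of Theorem \ref{thm:main}, Theorem \ref{thm:general}(i) yields a set of $g$ of full dimension such that
\begin{equation}\label{eq:short}
\|a_tx\|_\infty^n\gg_g(2+|t|)^{1-r}\qquad(t\in\mf a,\ x\in g\Lambda_0\setminus\{0\}).
\end{equation}

Fix such $g$ and $x$. Put $U=2+\|x\|_\infty$ and $y_i=\max\{|x_i|,U^{-n}\}$, so that $\prod y_i\le\max\{|x_1\dotsm x_n|,U^{-1}\}$. A unit of $K$ acts by a scalar on each of the $m$ blocks and preserves $g\Lambda_0$. By Dirichlet's unit theorem there is a unit $\epsilon$ for which the $m$ block products of $\epsilon y$ have comparable absolute values. Some $t$ with $|t|\ll\log U$ then makes all the coordinates of $a_t\epsilon y$ comparable in absolute value. Applying \eqref{eq:short} to $\epsilon x$ gives
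\[
\max\{|x_1\dotsm x_n|,U^{-1}\}\gg_g(\log U)^{1-r}.
\]
This is the desired bound when $U$ is large. Applied to large multiples of $x$, it also shows that $x_1\dotsm x_n\ne0$, which takes care of the finitely many remaining vectors.

Finally, the property is preserved when the blocks are rescaled by positive factors with product $1$. The lattices so obtained form a set of dimension $\dim G+m-1=nl-1$.
\end{proof}

\appendix

\section{Littlewood's Problem over Fields with Many Units}\label{app}

The argument below follows the use of Furstenberg's theorem by Einsiedler and Kleinbock \cite{EK}. Berend's theorem was applied to unit groups by Cerri \cite{Cer}.

\begin{prop}
Let $K$ have at least three archimedean places, and let $\alpha,\alpha'\in K_\infty$ and $\varepsilon>0$. Then there are $p,p',q\in\mc O_K$ with $q\ne0$ such that all components of $q\alpha-p$ and $q\alpha'-p'$ have modulus at most $1$, and
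\[
\prod_v\max\{1,|q|_v\}\,|q\alpha_v-p|_v\,|q\alpha'_v-p'|_v<\varepsilon .
\]
\end{prop}

\begin{proof}
Berend's theorem \cite{Ber} has the following consequence. Let $F$ be a number field of unit rank at least $2$ which is not a CM field. Then a closed subset of $F_\infty/\mc O_F$ which is invariant under a finite-index subgroup of $\mc O_F^\times$ is either the whole torus or a finite set of torsion points.

It follows that every orbit closure of $\mc O_K^\times$ in $K_\infty/\mc O_K$ contains a torsion point. This is immediate unless $K$ is a CM field. In that case let $F$ be its maximal real subfield, so that $K_\infty/\mc O_K$ is an equivariant quotient of $(F_\infty/\mc O_F)^2$. We first move the first coordinate to a torsion point, and then use the stabiliser of that point to do the same for the second.

Write $N(x)=\prod_v|x_v|_v$ and fix $\eta>0$. For each $x\in K_\infty$ there are $b\ne0$ and $p'$ in $\mc O_K$ such that $bx-p'$ has all components of modulus less than $1$ and
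\[
N(b)^2N(bx-p')<\eta .
\]
Indeed, we may take for $b$ a suitable unit times the order of the torsion point. By compactness, a finite set $\mc B$ of multipliers $b$ serves for all $x$.

By Minkowski's theorem, for large $U$ there are $p_0,q_0\in\mc O_K$ with $q_0\ne0$, $|q_0|_v\le U^{n_v}$ and $|q_0\alpha_v-p_0|_v\ll_KU^{-n_v}$ for all $v$. Choose $b\in\mc B$ and $p'$ for $x=q_0\alpha'$, and put $(p,q)=(bp_0,bq_0)$. If $U$ is large in terms of $\mc B$, then $|q\alpha_v-p|_v\le1$ and $\max\{1,|q|_v\}\le|b|_vU^{n_v}$. The product in the statement is therefore $\ll_KN(b)^2N(bx-p')<\eta$. Taking $\eta$ small completes the proof.
\end{proof}

\end{document}
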